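\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ec}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{ind}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{resulta}{Result A.}
\newtheorem*{resultb}{Result B}

\title[Rewiring invariants of the critical loop-soup]{The rewiring invariants of the critical planar Brownian loop-soup (or ``one coin per hole'')}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lehmkuehler, Qian and Werner showed that the Gaussian free field does not determine the trace of the critical planar Brownian loop-soup, by exhibiting a fair coin toss that the field does not see. We identify all the missing information. To each hole of each cluster, we attach the parity of the total winding of the loops around it. Given the field, these parities are independent fair coins. Together with the closed clusters, they generate the $\sigma$-field of all events that are invariant under rewiring, and so they determine every measurable function of the trace. The trace itself still cannot be reconstructed: two loop-soups that are conditionally independent given all these data spend zero time in each other's trace.
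\end{abstract}

\maketitle

\section{Introduction}

This paper is about what remains of a critical Brownian loop-soup when one forgets how its strands are hooked up at their intersection points. We begin with some background.

The Brownian loop-soup \cite{LW} in a simply connected planar domain is a Poisson collection of Brownian loops. Its \emph{trace} is the union of the loops. Two loops are in the same \emph{cluster} if a finite chain of intersecting loops joins them, and we call the closures of the clusters \emph{closed clusters}. At the critical intensity, the closed clusters and an independent sign for each of them define a Gaussian free field (GFF). This field determines the closed clusters, and its renormalized square is the renormalized occupation field of the loops \cite{LJ,QW,ALS}.

At an intersection point, four strands meet, and they can be paired in three ways. Changing the pairing is called a \emph{rewiring}. It merges two loops, splits a loop, or reverses a part of a loop, and it does not alter the trace. The critical loop-soup is reversible under these moves \cite{W1,LQW}.

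A natural conjecture was that the fields label the communication classes of the rewiring dynamics. Lehmkuehler, Qian and Werner \cite{LQW} disproved it. Their Theorem~1 says that, given the excursions of the loops away from the outer boundary of a cluster, the event that one of these loops surrounds a suitable point has probability $1/2$. They deduce that the fields do not determine the trace, the ambiguity concerning a thin fractal subset of that boundary, and they point out that there are many similar switchings. This leaves the question of finding the complete list of invariants.

\medbreak
We now describe our answer informally; the precise statements are Theorems~\ref{main} and~\ref{sing}. A \emph{hole} is a bounded component of the complement of a closed cluster. Its \emph{parity} is the sum modulo $2$ of the winding numbers around it of the loops that lie outside of it.

\begin{resulta}
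Given the GFF, the parities of the holes are independent fair coins.
\end{resulta}

The main result is that there is nothing else.

\begin{resulta}
A measurable function of the loop-soup is invariant under rewiring if and only if it is a function of the closed clusters and of the parities. In particular, every measurable function of the trace is determined by the GFF and by one coin per hole.
\end{resulta}

So the conjecture becomes true, in the sense of ergodic decomposition, once the parities are added: the rewiring dynamics equilibrates to the conditional law of the loop-soup given the closed clusters and the parities (Corollary~\ref{erg}).

One might now expect these data to determine the trace as a set. This fails, and the ambiguity is not confined to a thin fractal.

\begin{resultb}
Sample two loop-soups independently given the closed clusters and all the parities. Then each of them spends zero time in the trace of the other.
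\end{resultb}

This strengthens the non-determination results of \cite{LQW}. It is compatible with Result~A.2 because the trace is a dense set, which cannot be encoded by countably many measurable functions of itself. Tsirelson \cite{Ts} studied this phenomenon for random dense countable sets.

The cable-graph version of Result~A.1 is due to Werner \cite{W2}; see also \cite{LuW,Lu3}, and \cite{BCL,AL} for other uses of winding parities. We obtain Result~A.1 from the discrete statement by controlling the holes in the scaling limit. Result~A.2 is not a scaling limit of this kind. On a lattice, the number of jumps along each edge is a further invariant, and in the continuum there could a priori be invariants that no discrete model sees.

The paper is organized as follows. Section~\ref{S2} reviews what we need from earlier work, and contains the statement and proof of Results A.1 and A.2. Section~\ref{S3} proves Result~B and ends with open questions.

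\section{The invariants of rewiring}\label{S2}

\subsection{Review on clusters and the GFF}

By conformal invariance, we may and will work in $D=(0,1)^2$. Let $\Lc$ be the critical loop-soup in $D$, whose intensity is one half of the loop measure of \cite{LW}. Loops are unrooted and unoriented. The time parametrization of a Brownian loop is almost surely a function of the underlying curve, so we compare curves in the uniform distance modulo reparametrization. Two collections of curves are at distance at most $\delta$ if they can be matched within distance $\delta$, leaving out only curves of diameter at most $\delta$.

We use the following facts, which hold in discs as well. They come from \cite{SW,ALS2,ALS}; see Theorems 1 and 2 of \cite{ALS} and the description by nested CLE$_4$ in Section 3 of that paper.
\begin{enumerate}
\item[(C1)] The closed clusters are disjoint compact subsets of the domain. The components of the complement of a closed cluster in the sphere are Jordan domains with disjoint closures, bounded by loops of a nested CLE$_4$. For every $\delta>0$, only finitely many clusters and holes have diameter greater than $\delta$.
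\item[(C2)] Each closed cluster $\overline C_k$ determines a measure $\nu_k$ such that, if $(\sigma_k)$ are fair signs independent of each other and of $\Lc$, then $h=\sum_k\sigma_k\nu_k$ is a Dirichlet GFF. The closed clusters are measurable functions of $h$.
\end{enumerate}

List the holes $H_1,H_2,\dots$ by decreasing diameter, breaking ties by a fixed rule, and put $H_0=D$. By (C1), each loop is either contained in $H_i$ or disjoint from it. The parity of $H_i$ is
\[
\tau_i=\prod_{\lambda\in\Lc:\ \lambda\cap H_i=\emptyset}(-1)^{\ind(\lambda,H_i)} .
\]
Only loops of diameter at least $\diam H_i$ can contribute, and $\tau_0=1$. Let $\Fc$ be the completed $\sigma$-field generated by the closed clusters and $(\tau_i)$.

The \emph{carpet} $G_i$ is obtained by removing from $\overline{H_i}$ the open domains enclosed by the outer boundaries of the clusters contained in $H_i$. By (C1), the carpets are disjoint compact sets, and $\partial H_i\subset G_i$.

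\subsection{Rewirings and statement of Theorem \ref{main}}

Let $\alpha$ be the intersection local time of the loop-soup (see \cite{LG}). It is a measure on pairs of distinct times, on one loop or on two, at which the same point is visited. Let $\mu_z=\int_0^\infty p_D(t,z,z)\Pb^t_{z,z}\,dt$ be the measure on Brownian paths from $z$ to $z$ in $D$, and set
\[
\Lambda(d\Lc_0,d\beta,d\gamma)=\Pb(d\Lc_0)\int_D dz\,\mu_z(d\beta)\mu_z(d\gamma).
\]
Orient the loops at random, and write $\lambda^{s}$ for $\lambda$ rooted at time $s$. The Mecke formula and the definition of $\alpha$ give, for $F\ge0$,
\begin{align}
\Eb\sum_{\lambda\ne\lambda'}\int\alpha_{\lambda,\lambda'}(ds,dt)\,F(\Lc\setminus\{\lambda,\lambda'\},\lambda^{s},\lambda'^{\,t})&=\Lambda(F)/4,\label{split}\\
\Eb\sum_{\lambda}\int\alpha_{\lambda}(ds,dt)\,F(\Lc\setminus\{\lambda\},\lambda[s,t],\lambda[t,s])&=\Lambda(F)/2.\label{merged}
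\end{align}
Two of the three pairings at $z$ merge $\beta$ and $\gamma$, so each pairing has weight $\Lambda/4$. This is the reversibility of rewiring.

We say that a random variable $g(\Lc)$ is an \emph{invariant} if, almost surely, for $\alpha$-almost every pair of times, $g$ takes the same value for the three pairings. By \eqref{split} and \eqref{merged}, this property is not affected by changing $g$ on a null set. Any measurable $g$ that depends only on the trace is an invariant.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] The parities $(\tau_i)_{i\ge1}$ are independent fair signs, independent of $h$.
\item[(ii)] A random variable is an invariant if and only if it is $\Fc$-measurable.
\end{enumerate}
\end{theorem}

As in \cite{LQW}, let $\mathcal M_\delta$ be the Markov chain that performs each merger and each split at rate $\alpha$, provided that all the loops involved have time-length at least $\delta$. By \eqref{split} and \eqref{merged}, it is reversible and has a finite mean jump rate. Let $(\Lc^\delta_t)$ be this chain started from $\Lc$.

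\begin{corollary}\label{erg}
For every integrable $F$, almost surely and in $L^1$ along any sequence $\delta\downarrow0$,
\[
\lim_{\delta\to0}\lim_{T\to\infty}\frac1T\int_0^TF(\Lc^\delta_t)\,dt=\Eb[F(\Lc)\mid\Fc].
\]
\end{corollary}

\begin{proof}
The inner limit is the conditional expectation given the invariant $\sigma$-field of $\mathcal M_\delta$. These $\sigma$-fields decrease to the one generated by the invariants, which is $\Fc$. Apply reverse martingale convergence.
\end{proof}

A rewiring changes neither the clusters nor the sum of the indices modulo $2$, so the ``if'' part of (ii) is immediate. The plan for the converse is the following.
\begin{enumerate}
\item We cut the loops along a sparse family of small discs. A spectral gap estimate shows that an invariant is nearly a function of the unordered pieces outside the discs (Section~\ref{cut}). This is the only step that uses invariance.
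\item Functions of these pieces have lattice approximations. The lattice loop-soup is a local function of a Gaussian vector, apart from one coin per large dual cluster (Section~\ref{lattice}).
\item These coins converge to the parities (Section~\ref{dual}).
\item A bounded number of sparse families, with a boundary layer, cover $D$. A Gaussian variance inequality (Section~\ref{gauss}) then shows that only the coins and a blurred version of the field matter (Section~\ref{concl}).
\end{enumerate}
Deducing measurability from insensitivity to local resampling is a familiar idea; compare \cite{SS,GM}.

\subsection{Cutting the loops along small discs}\label{cut}

Let $K$ be a large integer, fixed below. An \emph{$r$-family} is a finite collection of open discs $B$ of radius $r$ such that the concentric discs $B'$ of radius $Kr$ have disjoint closures contained in $D$. For an open set $S$, let $\Ec_S=\Ec_S(\Lc)$ be the unordered collection formed by the loops that avoid $\overline S$ and by the unoriented excursions of the other loops away from $\overline S$.

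\begin{proposition}\label{forget}
If $g$ is a bounded invariant, then $\|g-\Eb[g\mid\Ec_S]\|_2\to0$ as $r\to0$, uniformly over the unions $S$ of $r$-families.
\end{proposition}

\subsubsection{Marked excursions}
Rescale one disc $B'$ to the unit disc. Let $\nu_{x,y}$ be the measure on Brownian excursions from $x$ to $y$ in $B'$, normalized to have mass $|x-y|^{-2}\ge1/4$. The mass $a(x,y)$ of the excursions that hit $\overline B$ is $O(1/\log K)$, uniformly in $x,y$. We fix $K$ so that $a\le1/8$.

We now mark some of the excursions that the loops make inside the discs $B'$. Those that hit $\overline B$ are all marked. The others are marked independently, with probability $(1/4-a(x,y))/(|x-y|^{-2}-a(x,y))$. The measure $\hat\nu_{x,y}$ on marked excursions then has mass $1/4$, \emph{whatever the endpoints}. Put $P_{x,y}=4\hat\nu_{x,y}$.

Removing the marked excursions cuts the loops that contain them into \emph{arcs}. Let $\Gc$ be generated by the unordered collection of unoriented arcs, and by the unmarked loops that are not contained in a disc $B'$. Let $\pi_B$ be the pairing that the marked excursions induce on the endpoints lying on $\partial B'$. The next lemma is a version of the resampling property of \cite{W1}.

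\begin{lemma}\label{unif}
Given $\Gc$, the pairings $\pi_B$ are independent and uniform. Given also the pairings, the marked excursions are independent with laws $P_{x,y}$, and the loops contained in the discs $B'$ form independent loop-soups.
\end{lemma}

\begin{proof}
Let $\check\mu_{x,y}$ be the Green's measure on Brownian paths from $x$ to $y$ in $D$, weighted by the probability that the path has no marked excursion. Set $\hat\nu_{x,y}=0$ if $x$ and $y$ are on different circles. Both kernels are symmetric under time-reversal. By excursion theory, the loop measure restricted to loops with exactly $n\ge1$ marked excursions is the image under concatenation of
\[
\frac{c^n}{n}\int\prod_{i=1}^n\check\mu_{y_{i-1},x_i}\otimes\hat\nu_{x_i,y_i}\,dx_i\,dy_i,\qquad y_0=y_n,
\]
where $c$ is a normalizing constant. The sum of the masses is finite, because the Green's function is integrable over pairs of points on the circles.

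Exactly $2^{n-1}(n-1)!$ pairings of the ends of $n$ labelled arcs produce a single loop, and $2^{n-1}(n-1)!/(2^nn!)=1/(2n)$. At intensity $1/2$, the exponential formula therefore shows that the law of the collection of marked loops is proportional to
\[
\sum_{n\ge0}\frac{c^n}{2^nn!}\int dx_1\cdots dx_{2n}\prod_{i=1}^n\check\mu_{x_{2i-1},x_{2i}}\sum_\pi\prod_{\{i,j\}\in\pi}\hat\nu_{x_i,x_j},
\]
where $\pi$ runs over all pairings. The mass of $\hat\nu_{x,y}$ is constant on each circle, and the unmarked loops form an independent Poisson process. The lemma follows.
\end{proof}

\subsubsection{Stars}
A \emph{star} consists of four paths in $B'$, going from four points $x_1,\dots,x_4$ of $\partial B'$ to a common point of $B$. Each pairing of the four points glues a star into two excursions.

\begin{lemma}\label{star}
There is an absolute constant $p\in(0,1)$ such that, for all distinct $x_1,\dots,x_4$, some probability measure $Q$ on stars has the following properties for each of the three pairings $\{i,j\},\{k,l\}$. The law of the two glued excursions is at most $p^{-1}P_{x_i,x_j}\otimes P_{x_k,x_l}$. Their joint law with the two junction times is absolutely continuous with respect to $P_{x_i,x_j}\otimes P_{x_k,x_l}\otimes\alpha$.
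\end{lemma}

\begin{proof}
Let $\kappa_{x,z}$ be the Poisson-kernel measure on paths from $x$ to $z$. We normalize it so that cutting a path under $\nu_{x,y}$ at a time chosen according to Lebesgue measure gives $\int dz\,\kappa_{x,z}\otimes\kappa_{y,z}$. Put $m=\int_Bdz\bigotimes_{i}\kappa_{x_i,z}$.

For each pairing, gluing maps $m$ to $\nu_{x_i,x_j}\otimes\nu_{x_k,x_l}\otimes\alpha$, restricted to intersections in $B$. Let $\alpha_B$ be the total intersection local time in $B$ of the two glued excursions. The Poisson kernel is bounded above and below on $B$, and the squared Green's function is integrable. There are therefore absolute constants $c_1,C_1>0$ such that $|m|\ge c_1$ and, for each pairing,
\[
\int\alpha_B\,dm=\int\alpha_B^2\,d(\nu_{x_i,x_j}\otimes\nu_{x_k,x_l})\le C_1 .
\]
Restrict $m$ to the stars for which all three values of $\alpha_B$ are at most $M=6C_1/c_1$. By Markov's inequality, the remaining mass is at least $c_1/2$. Each glued image of the restriction is at most $M\,\nu_{x_i,x_j}\otimes\nu_{x_k,x_l}$ and is carried by excursions that hit $B$, which are marked. Normalizing the restriction gives $Q$.
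\end{proof}

Given $\Gc$ and the pairings, we can now sample the marked excursions in $B'$ as follows. Group the $N$ pairs of $\pi_B$ uniformly at random into $\lfloor N/2\rfloor$ couples, so that each couple is a quadruple of endpoints. Declare each quadruple \emph{active} independently with probability $p$. For an active quadruple, sample a star from $Q$ and glue it according to $\pi_B$. For an inactive one, use the normalized difference between the product law and $p$ times the glued law. The leftover pair, if any, is treated directly.

Let $R_B$ record the quadruples, the stars, the other marked excursions and the loops contained in $B'$. Since $\pi_B$ is uniform and $Q$ does not depend on the pairing, the pairings within the active quadruples are independent and uniform given $\Gc$ and $R_B$.

\subsubsection{A spectral gap}

\begin{lemma}\label{gap}
Conditionally on $\Gc$, every centered function $\phi$ of $\pi_B$ satisfies
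\[
\Eb\big[\Eb[\phi\mid R_B]^2\big]\le(1-2p/9)\,\Eb[\phi^2].
\]
\end{lemma}

\begin{proof}
We may assume $N\ge2$, and we label the endpoints $1,\dots,2N$. The left-hand side is $\langle\phi,A\phi\rangle$, where $A$ is the Markov operator that chooses the active quadruples and re-pairs each of them uniformly. It is self-adjoint and commutes with permutations of the labels.

Let $\phi$ be a non-constant eigenfunction. Some transposition, say $(1\,2)$, does not fix it. Replacing $\phi$ by a multiple of $\phi-(1\,2)\phi$, we may assume that $(1\,2)\phi=-\phi$ and $\|\phi\|=1$. For $j\ge3$, put $b=\langle\phi,(1\,j)\phi\rangle$. Antisymmetry gives $\langle\phi,(2\,j)\phi\rangle=b$ and $\langle(1\,j)\phi,(2\,j)\phi\rangle=-b$. Hence
\[
0\le\|\phi-(1\,j)\phi-(2\,j)\phi\|^2=3-6b,
\]
so that $b\le1/2$.

Let $A_1$ be the operator that uniformly re-pairs the pair containing $1$ with one other pair, chosen uniformly. The transposition of $1$ with its partner does nothing, so
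\[
A_1=\frac13+\frac23\cdot\frac{\sum_{j\ne1}(1\,j)-1}{2N-2},\qquad\text{and thus}\qquad\langle\phi,A_1\phi\rangle\le\frac23 .
\]
The point $1$ lies in an active quadruple with probability $p'\ge2p/3$, independently of $\pi_B$. On that event we apply Jensen's inequality, revealing the pairing outside this quadruple. On the complementary event we reveal all of $\pi_B$. This gives
\[
\langle\phi,A\phi\rangle\le p'\langle\phi,A_1\phi\rangle+1-p'\le1-2p/9.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{forget}]
Write $\pi=(\pi_B)$ and $R=(R_B)$. Changing the pairing at one star is a rewiring. By the absolute continuity in Lemma~\ref{star}, it almost surely does not change $g$. Given $\Gc$ and $R$, the pairings at the stars are uniform on a finite product set, so $g$ is a function of $\Gc$ and $R$.

Given $\Gc$, the pairs $(\pi_B,R_B)$ are independent. The conditional expectation operator between $L^2(\pi)$ and $L^2(R)$ is therefore a tensor product, and the bound of Lemma~\ref{gap} holds for it and for its adjoint. (This is the tensorization of maximal correlation \cite{Wi}.) With $g'=g-\Eb[g\mid\Gc]$, we get $\|\Eb[g'\mid\Gc,\pi]\|_2^2\le(1-2p/9)\|g'\|_2^2$. By Pythagoras' theorem,
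\begin{equation}\label{key}
\|g-\Eb[g\mid\Gc]\|_2^2\le\frac9{2p}\,\|g-\Eb[g\mid\Gc,\pi]\|_2^2 .
\end{equation}

Replace each marked excursion by a chord and delete the loops contained in the discs $B'$. The result is a function of $\Gc$ and $\pi$, at distance at most $2Kr$ from $\Lc$. Bounded Lipschitz functions of $\Lc$ are dense in $L^2$, so the right-hand side of \eqref{key} tends to $0$, uniformly in the family.

Finally, every excursion that hits $\overline B$ is marked. So $\Gc$ is determined by $\Ec_S$ and by the independent variables used to mark the other excursions. Averaging $\Eb[g\mid\Gc]$ over these variables gives a function of $\Ec_S$ that is at least as close to $g$.
\end{proof}

\subsection{The lattice model}\label{lattice}

Let $\eps$ be a negative power of $2$. The critical random walk loop-soup $\Lc^\eps$ in $D\cap\eps\mathbb Z^2$ can be sampled as follows.
\begin{enumerate}
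\item[(D1)] Sample a GFF $h^\eps$, with zero boundary values and density proportional to $\exp(-\frac12\sum_e(\nabla_eh)^2)$. Open each edge $e=xy$ independently with probability $1-\exp(-2(h^\eps_xh^\eps_y)_+)$.
\item[(D2)] Join two adjacent faces when the edge between them is closed. This defines the \emph{dual clusters}. Color the one that runs along $\partial D$ with $+1$, and the others with independent fair signs.
\item[(D3)] Put $N_e=0$ on closed edges. On open edges, sample $N_e$ independently, odd if the two adjacent colors differ and even otherwise. With $\beta_e=|h^\eps_xh^\eps_y|$, the weight of $N_e=n\ge1$ is $\beta_e^n/n!$ and that of $N_e=0$ is $1-e^{-\beta_e}$.
\item[(D4)] Draw $N_e$ strands along each edge, and pair the strands uniformly and independently at each site.
\end{enumerate}
This is a rearrangement of known couplings \cite{Lu1,W1,LuW,WP}. Given $|h^\eps|$, the jump numbers of the loop-soup form a random current with weights $\beta_e$, and the pairings are uniform. The sign clusters of the cable-graph GFF are obtained by opening each unused edge with probability $1-e^{-\beta_e}$, and their signs are independent. An open edge has total weight $\sinh\beta_e$ for either parity. The odd edges thus form a uniform even subgraph of the open edges, which is (D2); this is the parity statement of \cite{W2}. Note that the color of a face is $(-1)$ to the total index of $\Lc^\eps$ around it.

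We will use the stability of Brownian intersections (see \cite{Lu2}). If two independent Brownian paths, loops or excursions meet in an open set, then they have compact subpaths in that set whose small uniform perturbations still meet. Indeed, just after hitting the other path, a Brownian path makes arbitrarily small self-crossing circuits around the hitting point.

We can couple the models along a sequence $\eps\to0$ so that almost surely,
\begin{equation}\label{conv}
\Lc^\eps\to\Lc,\qquad h^\eps\to h,\qquad\text{each closed cluster is a Hausdorff limit of open clusters.}
\end{equation}
The first convergence is \cite{LT}. By \cite[Theorem 3]{ALS}, the fields converge as distributions, jointly with the $k$-th largest open cluster and its sign for each $k$. The limiting clusters are those associated to the limiting field by (C2).

To see that the two limits are compatible, take a joint subsequential limit. By stability, each cluster of $\Lc$ is contained in a limiting cluster. The closed clusters of $\Lc$ and the limiting clusters have the same law. So, for each finite family of rational discs, the event that one set meets all of them is almost surely the same for the two collections. Both collections are disjoint and locally finite, so they coincide. The signs remain independent of the loops in the limit.

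\subsection{Dual clusters and carpets}\label{dual}

We view a dual cluster as a connected union of dual edges.

\begin{lemma}\label{shadow}
Almost surely, if a Jordan curve contained in a closed cluster separates two points $x$ and $y$, then for all small $\eps$, open edges separate some fixed neighborhoods of $x$ and $y$.
\end{lemma}

\begin{proof}
Let $B$ be a rational disc with $\overline B\subset D$. Its \emph{pieces} are the loops contained in $B$, which form a loop-soup $\Lc_B$, and the excursions in $B$ of the other loops. Finite chains of intersecting pieces define \emph{$B$-clusters}.

Only finitely many excursions meet a given compact subset of $B$. Given their endpoints, they are independent Brownian excursions, independent of $\Lc_B$. An excursion that hits the closure of a cluster of $\Lc_B$ hits the cluster itself, because it makes small circuits around the hitting point. Now apply (C1) to $\Lc_B$. Near a point that lies on no excursion, only finitely many clusters of $\Lc_B$ can be attached to excursions. Hence the closure in $B$ of a $B$-cluster is the union of its excursions and of the closures of its clusters of $\Lc_B$. It follows that these closures are disjoint, and that they cover $\overline C\cap B$ for each cluster $C$ of $\Lc$.

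By Sierpi\'nski's theorem, an arc is not a countable disjoint union of two or more nonempty closed sets. So every compact arc in $\overline C\cap B$ lies in the closure of a single $B$-cluster.

Cut the Jordan curve into arcs $\eta_1,\dots,\eta_n$, indexed cyclically, with $\eta_i$ contained in a rational disc $B_i$ at positive distance from $x$, $y$ and $\partial D$. Choose a rational disc $b_i\subset B_i\cap B_{i+1}$ around the common endpoint of $\eta_i$ and $\eta_{i+1}$. This endpoint is in the closure of a $b_i$-cluster, and we pick a point $z_i$ on one of its pieces. By disjointness, the $B_i$-cluster whose closure contains $\eta_i$ contains both $z_{i-1}$ and $z_i$.

These two points are thus joined by a finite chain of pieces of $B_i$. By stability and \eqref{conv}, the chains give for small $\eps$ a closed path of open edges that is homotopic to the Jordan curve in $\bigcup_iB_i$. This path has different indices around $x$ and $y$.
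\end{proof}

\begin{proposition}\label{carpets}
Almost surely, the following holds.
\begin{enumerate}
\item[(a)] Suppose that, along a subsequence, dual clusters converge in the Hausdorff sense to a set $\Gamma$ that is not a point. Then $\Gamma\subset G_i$ for some $i$, and these dual clusters eventually have color $\tau_i$.
\item[(b)] For each $i$, there are dual clusters of diameter at least $\diam H_i-o(1)$ that lie within distance $o(1)$ of $G_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $C$ be a cluster. Collapse to a point the closure of each component of the complement of $\overline C$ in the sphere. By (C1) and Moore's theorem, the quotient is a sphere. Any two of its points are separated by a Jordan curve that avoids the countably many collapsed points, and this curve lifts to a Jordan curve in $\overline C$. By Lemma~\ref{shadow}, the image of $\Gamma$ is therefore a single point. In other words, $\Gamma$ lies in the closure of one component of the complement of $\overline C$.

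Let $H_i$ be the smallest of the sets $H_0,H_1,\dots$ whose closure contains $\Gamma$. For every cluster $C\subset H_i$, the component just found must be the unbounded one. Hence $\Gamma\subset G_i$.

Call a loop \emph{large} if its diameter exceeds $\diam(\Gamma)/2$. We claim that some $z\in\Gamma$ lies on no large loop. Otherwise, since there are finitely many large loops, $\Gamma$ lies in one cluster $C$, and so in the boundary of one component $O$ of the complement of $\overline C$. It then contains an arc of a CLE$_4$ loop and has dimension $3/2$ \cite{Be}. On the other hand, for each large loop $\lambda$ of $C$, the set $\Gamma\cap\lambda$ lies in the boundary of the component of $\mathbb C\setminus\lambda$ that contains $O$. That boundary has dimension $4/3$ \cite{LSW}, a contradiction.

A loop has index zero around any connected set of larger diameter that it avoids. By \eqref{conv}, the color of our dual clusters is thus eventually the product of $(-1)^{\ind(\lambda,z)}$ over the large loops. Those contained in $H_i$ have index zero around $z\in G_i$. The others have the same index around $z$ as around $H_i$. Loops outside $H_i$ that are not large have index zero around $H_i$. So the product is $\tau_i$.

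(b) For $i=0$, take the dual cluster along $\partial D$. Otherwise, let $H_i$ be a hole of $C$, let the open clusters $C^\eps$ converge to $\overline C$, and fix $z\in H_i$. Let $H^\eps$ be the component of $\mathbb C\setminus C^\eps$ containing $z$. A contour following $\partial H^\eps$ very closely from within $H^\eps$ crosses only closed edges, so the faces that it visits belong to one dual cluster.

This dual cluster has diameter at least $\diam H_i-o(1)$. It comes within $\eps$ of a point of $C^\eps$ nearest to $z$, hence within $o(1)$ of $\partial H_i$. By (a) and the disjointness of the carpets, all its subsequential limits lie in $G_i$.
\end{proof}

\subsection{A Gaussian inequality}\label{gauss}

The next lemma combines Lions' lemma on domain decomposition \cite{Li} with the Wiener chaos expansion.

\begin{lemma}\label{tensor}
Let $X$ be a finite-dimensional Gaussian vector whose inverse covariance is the quadratic form $\mathsf E$, and let $I_0,\dots,I_m$ be sets of coordinates. Suppose that every vector $x$ can be written as $\sum_jx_j$, with $x_j$ supported in $I_j$ and $\sum_j\mathsf E(x_j)\le A\,\mathsf E(x)$. Then, for all $F\in L^2$,
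\[
\Var F(X)\le A\sum_{j=0}^m\Eb\big[\Var(F(X)\mid X_{I_j^c})\big].
\]
\end{lemma}

\begin{proof}
Let $q_j$ be the $\mathsf E$-orthogonal projection onto the vectors supported in $I_j$. By the Cauchy--Schwarz inequality,
\[
\mathsf E(x)=\sum_j\mathsf E(q_jx,x_j)\le\Big(\sum_j\mathsf E(q_jx)\Big)^{1/2}\big(A\,\mathsf E(x)\big)^{1/2},
\]
so $\sum_jq_j\ge1/A$. Conditioning on $X_{I_j^c}$ acts on the $k$-th chaos as $(1-q_j)^{\otimes k}$, which is at most $(1-q_j)\otimes1^{\otimes(k-1)}$. Therefore $\sum_j(1-(1-q_j)^{\otimes k})\ge1/A$ for all $k\ge1$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{main}}\label{concl}

Fix $\eta>0$ and a small $r>0$. In what follows, $c_0$ denotes absolute constants.

\subsubsection{The coins}
Choose $\rho\in(r/8,r/4)$ that is almost surely not the diameter of a hole. Let $H_1,\dots,H_n$ be the holes of diameter greater than $\rho$, and call a dual cluster \emph{big} if its diameter exceeds $\rho$. Choose disjoint neighborhoods $O_0,\dots,O_n$ of $G_0,\dots,G_n$ that are finite unions of rational discs, in such a way that $\mathbf O=(O_0,\dots,O_n)$ is a measurable function of $h$. By Proposition~\ref{carpets}, almost surely for small $\eps$:
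\begin{itemize}
\item[($*$)] every big dual cluster lies in some $O_i$ and has color $\tau_i$, and every $O_i$ contains a big dual cluster.
\end{itemize}

We now guess $\mathbf O$ from a blurred observation of the field. Divide $D$ into dyadic squares $Q$ of side $\sigma\le r$, and let $(Z_Q)$ be standard Gaussian variables, independent of each other and of everything else. Writing $\bar f_Q$ for the average of $f$ over $Q$, put
\[
Y=(\bar h_Q+Z_Q)_Q,\qquad Y^\eps=(\bar h^\eps_Q+Z_Q)_Q .
\]
The variance of $h^\eps(\varphi)$ is at most $c_0\|\varphi\|_2^2$, so \eqref{conv} gives $\bar h^\eps_Q\to\bar h_Q$ in probability. Because of the Gaussian noise,
\begin{equation}\label{tv}
\text{the law of $(\Lc,h,Y^\eps)$ converges in total variation to that of $(\Lc,h,Y)$.}
\end{equation}
For smooth $\varphi$, we have $\sum_QY_Q\int_Q\varphi\to h(\varphi)$ in $L^2$ as $\sigma\to0$. The discrete variable $\mathbf O$ agrees, with probability as close to $1$ as we like, with an almost surely continuous function of finitely many variables $h(\varphi)$. We can therefore fix $\sigma$ and a measurable function $\mathsf O$, whose values are finite lists of disjoint open sets, such that $\Pb[\mathsf O(Y)\ne\mathbf O]<\eta^2$. Let $E^\eps$ be the event that ($*$) holds and $\mathsf O(Y^\eps)=\mathbf O$. By \eqref{tv}, we have $\Pb[E^\eps]>1-\eta^2$ for small $\eps$.

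Enlarging the probability space, we realize (D1)--(D4) with a family $U$ of independent standard Gaussian variables, independent of $h^\eps$ and attached to the edges, sites and faces. They decide which edges are open, the numbers $N_e$ and the pairings. A dual cluster that is not big gets the sign of the variable at its lexicographically first face. The big dual clusters, other than the outer one, are colored by separate coins. Put $X=(h^\eps,U)$.

Set $\zeta_0=1$. For $i\ge1$, let $\zeta_i$ be the color of the first big non-outer dual cluster contained in the set with index $i$ in $\mathsf O(Y^\eps)$. If there is no such set or no such cluster, let $\zeta_i$ be a fresh coin. These rules select distinct coins, in a way that depends only on $(X,Y^\eps)$. Hence $(\zeta_i)_{i\ge1}$ are independent fair signs, independent of $(X,Y^\eps)$. On $E^\eps$, we have $\zeta_i=\tau_i$ for all $i\le n$.

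Since $n\to\infty$ as $r\to0$, letting $\eps$, then $\eta$ and $r$ tend to $0$ proves part (i).

\subsubsection{Covering the square}
Let $g$ be an invariant with $|g|\le1$; it suffices to treat this case. Consider the discs of radius $r$ centered at the points of $(r/4)\mathbb Z^2$ that are at distance greater than $Kr$ from $\partial D$. They split into $m=(8K+1)^2$ classes, each of which is an $r$-family. Let $S_1,\dots,S_m$ be the unions of these classes, and let $S_0$ be the set of points of $D$ at distance less than $(K+2)r$ from $\partial D$.

Let $S_j^-$ be the set of points of $\overline D$ at distance greater than $r/2$ from $D\setminus S_j$. There is a partition of unity $\chi_0,\dots,\chi_m$ on $\overline D$, with $\chi_j$ supported in $S_j^-$ and $|\nabla\chi_j|\le c_0/r$.

If $r$ was chosen small enough, there are continuous functions $F_0,\dots,F_m$, bounded by $1$, with
\[
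\|g-F_j(\Ec_{S_j}(\Lc))\|_2\le\eta\qquad(0\le j\le m).
\]
For $j\ge1$, this is Proposition~\ref{forget}. For $j=0$, it holds because every loop avoids $\overline{S_0}$ once $r$ is small. Almost surely, whenever a loop touches $\partial S_j$, it visits both sides at arbitrarily close times. So \eqref{conv} implies that $\Ec_{S_j}(\Lc^\eps)\to\Ec_{S_j}(\Lc)$.

Now $\Ec_{S_j}(\Lc^\eps)$ depends only on the numbers $N_e$ and the pairings within distance $2\eps$ of $D\setminus S_j$. These depend on nearby coordinates of $X$ and on the colors of nearby faces. To find the color of a face, explore its dual cluster until the exploration ends or its diameter exceeds $\rho$. In the first case, the color is read from $U$. In the second case, on $E^\eps$, it equals $\zeta_i$, where $i$ is the index of the set of $\mathsf O(Y^\eps)$ containing the face.

Consequently, $F_j(\Ec_{S_j}(\Lc^\eps))$ agrees on $E^\eps$ with a variable $f_j$, bounded by $1$, that depends only on
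\begin{itemize}
\item the coordinates of $X$ located outside $S_j^-$;
\item $Y^\eps$, and the $\zeta_i$ whose index appears in $\mathsf O(Y^\eps)$.
\end{itemize}
For small $\eps$, we have $\|g-f_j\|_2\le4\eta$ for all $j$.

\subsubsection{Averaging out the local variables}
Given $(Y^\eps,\zeta)$, the vector $X$ is Gaussian, with inverse covariance
\[
\mathsf E(f,u)=\sum_e(\nabla_ef)^2+\sum_Q\bar f_Q^{\,2}+|u|^2 .
\]
Put $\|f\|^2=\eps^2\sum_xf(x)^2$. The Poincar\'e inequality in each square gives $\|f\|^2\le c_0\sigma^2\mathsf E(f,0)$. Since $\sigma\le r$,
\[
\mathsf E(\chi_jf,\chi_ju)\le2\sum_e(\nabla_ef)^2+c_0(r^{-2}+\sigma^{-2})\|f\|^2+|u|^2\le c_0\,\mathsf E(f,u).
\]
So Lemma~\ref{tensor} applies with an absolute constant, $I_j$ being the set of coordinates located in $S_j^-$. The variable $f_j$ does not depend on these coordinates. With $\Psi(Y^\eps,\zeta)=\Eb[f_0\mid Y^\eps,\zeta]$, we obtain
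\[
\|f_0-\Psi(Y^\eps,\zeta)\|_2^2\le c_0\sum_{j=1}^m\|f_0-f_j\|_2^2\le c_0\eta^2 .
\]

The function $\Psi$ is bounded by $1$ and uses only the coins whose index appears in $\mathsf O(Y^\eps)$. On $E^\eps$, we can therefore replace $\zeta$ by $\tau$. By \eqref{tv}, we can then replace $Y^\eps$ by $Y$. For small $\eps$, this gives
\[
\|g-\Psi(Y,\tau)\|_2\le c_0\eta .
\]
The vector $Y$ is a function of the closed clusters and of variables independent of $\Lc$. Hence $\Eb[\Psi(Y,\tau)\mid\Lc]$ is $\Fc$-measurable, and it is within $c_0\eta$ of $g$. Since $\eta$ is arbitrary, $g$ is $\Fc$-measurable. This proves part (ii). \qed

\section{The trace is not determined by its invariants}\label{S3}

\subsection{Statement of Theorem \ref{sing}}

\begin{theorem}\label{sing}
Let $\Xi$ be an invariant with values in a Polish space, for instance the collection of closed clusters together with all the parities. Let $\Lc$ and $\Lc'$ be two critical loop-soups that share the value of $\Xi$ and are conditionally independent given it. Then almost surely, every loop of $\Lc$ spends zero time in the trace of $\Lc'$.
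\end{theorem}

The idea is that a typical point of a loop can be split off into a small loop at infinitely many scales. If $\Xi$ could locate such points, reversibility would force the small loops to spend too much time on them.

We need one classical fact \cite{Ta}. The occupation measure of a planar Brownian path is a constant multiple of the restriction to its range of the Hausdorff measure with gauge $r^2\log(1/r)\log\log\log(1/r)$. By local absolute continuity, the same is true of each loop. Distinct loops spend zero time on each other. So the total occupation measure $T$ of $\Lc$ is bounded by the same multiple of this Hausdorff measure.

\subsection{Proof of Theorem \ref{sing}}

We start with an estimate for a single path.

\begin{lemma}\label{div}
Let $\alpha$ be the self-intersection local time of a two-sided planar Brownian motion, and let $A(s,t)=\alpha\big((s,t)\times([-1,1]\setminus[s,t])\big)$. Almost surely, for every $v>0$,
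\[
\int_{-v<s<0<t<v}\frac{\alpha(ds,dt)}{A(s,t)}=\infty .
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$. For $M>1$, put $\Delta_n=\{s<0<t:\ M^{-n-1}<t-s\le M^{-n}\}$, and let $\Theta_n$ be the integral over $\Delta_n$. By scaling and Blumenthal's law, $\alpha$ almost surely charges $\{s<0<t:\ t-s\le1\}$. So we can fix $M$ such that $\Pb[\alpha(\Delta_0)>0]>1-\eta$. Note that $M^n\alpha(\Delta_n)$ has the law of $\alpha(\Delta_0)$.

For $s<s'<t<t'$, the density of $\Eb[\alpha(ds,dt)\alpha(ds',dt')]$ is $(2\pi)^{-2}(ab+bc+ca)^{-1}$, where $a,b,c$ are the three successive time gaps. Its integral over $s'$ and $t'\le1$ is $O(\log(2/(t-s)))$. The other ordering is symmetric. Thus, for $n\ge1$,
\[
\Eb\int_{\Delta_n}A\,d\alpha\le C_M\,nM^{-2n}.
\]
By the Cauchy--Schwarz inequality, $\Theta_n\ge\alpha(\Delta_n)^2/\int_{\Delta_n}A\,d\alpha$. Markov's inequality then gives $\theta>0$ such that $\Pb[\Theta_n\ge\theta/n]\ge1-2\eta$ for all $n\ge1$.

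If an event $E=\{\sum_{n\ge n_0}\Theta_n\le L\}$ had probability greater than $2\eta$, we would get
\[
L\ge\sum_{n\ge n_0}\frac\theta n\,(\Pb[E]-2\eta)=\infty .
\]
So all tails of $\sum_n\Theta_n$ are infinite with probability at least $1-2\eta$, and $\eta$ is arbitrary.
\end{proof}

Fix $\delta>0$, and write $|\lambda|$ for the time-length of $\lambda$. Let $R$ be the union of the loops of $\Lc'$ with $|\lambda|>\delta$, and put $p(x)=\Pb[x\in R\mid\Xi]$, using a regular conditional law. By the fact recalled above, $T(R)$ is at most the total time-length of these loops, which has finite mean. Conditional independence gives
\[
\Eb\int p\,dT=\Eb[T(R)]<\infty .
\]

Under $\Lambda$, the configuration in which $\beta$ and $\gamma$ are separate and the one in which they are merged have the same $\Xi$, and so the same function $p$. Let $A$ be the total intersection local time of $\beta$ with the loops of $\Lc_0\cup\{\gamma\}$ that have time-length greater than $\delta$. Define
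\[
F(\Lc_0,\beta,\gamma)=\one_{\{|\beta|\le\delta<|\gamma|\}}\,\frac1A\int_0^{|\beta|}p(\beta_u)\,du .
\]
In \eqref{split}, summing over the second loop cancels the factor $1/A$. Therefore $\Lambda(F)/4\le\Eb\int p\,dT<\infty$. By \eqref{merged} and Fubini's theorem,
\[
\Eb\sum_{\lambda\in\Lc}\int_0^{|\lambda|}p(\lambda_u)\,\Theta(\lambda,u)\,du=\Lambda(F)/2<\infty .
\]
Here $\Theta(\lambda,u)$ is the integral of $\alpha_\lambda(ds,dt)/A$ over the time intervals $[s,t]$ that contain $u$, have length at most $\delta$, and leave a remainder of length greater than $\delta$.

Suppose that $|\lambda|>\delta$. For almost every $u$, the point $\lambda_u$ is visited at no other time and by no other loop. For short intervals around $u$, the quantity $A$ then involves only the part of $\lambda$ near time $u$. The law of this part is absolutely continuous with respect to that of two-sided Brownian motion, so $\Theta(\lambda,u)=\infty$ by Lemma~\ref{div}.

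It follows that $p(\lambda_u)=0$ for almost every $u$. In other words, the loops of $\Lc$ with $|\lambda|>\delta$ almost surely spend zero time in $R$. Letting $\delta\to0$ completes the proof. \qed

\subsection{Further comments}

Theorem~\ref{main} identifies the invariants of rewiring exactly. For measurable functions of the trace, it shows that they are all $\Fc$-measurable. We have not shown that every parity can be read from the trace alone, viewed as a bare subset of the plane.

The critical intensity was used in Lemma~\ref{unif}, where it makes the pairings in different discs independent, and in the Gaussian description of the lattice model. It would be interesting to know whether the closed clusters and the parities also generate the invariants at subcritical intensities.

\begin{thebibliography}{99}

\bibitem{AL} J.~Aru and T.~Lupu. Renormalised two-point functions of CLE$_4$ gaskets. arXiv:2604.15146, 2026.

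\bibitem{ALS2} J.~Aru, T.~Lupu and A.~Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375, 2020.

\bibitem{ALS} J.~Aru, T.~Lupu and A.~Sep\'ulveda. Excursion decomposition of the 2D continuum GFF. arXiv:2304.03150, 2023.

\bibitem{Be} V.~Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36, 2008.

\bibitem{BCL} T.~van de Brug, F.~Camia and M.~Lis. Spin systems from loop soups. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{GM} E.~Gwynne and J.~Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70, 2020.

\bibitem{LSW} G.~F. Lawler, O.~Schramm and W.~Werner. The dimension of the planar Brownian frontier is $4/3$. \emph{Math. Res. Lett.} 8, 2001.

\bibitem{LT} G.~F. Lawler and J.~A. Trujillo Ferreras. Random walk loop soup. \emph{Trans. Amer. Math. Soc.} 359, 2007.

\bibitem{LW} G.~F. Lawler and W.~Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128, 2004.

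\bibitem{LG} J.-F. Le Gall. Some properties of planar Brownian motion. In \emph{Lecture Notes in Math.} 1527, Springer, 1992.

\bibitem{LJ} Y.~Le Jan. \emph{Markov paths, loops and fields}. Lecture Notes in Math. 2026, Springer, 2011.

\bibitem{LQW} M.~Lehmkuehler, W.~Qian and W.~Werner. Parity questions in critical planar Brownian loop-soups (or ``where did the free planar bosons go?''). arXiv:2403.07830, 2024.

\bibitem{Li} P.-L. Lions. On the Schwarz alternating method I. In \emph{First International Symposium on Domain Decomposition Methods for Partial Differential Equations}, SIAM, 1988.

\bibitem{Lu1} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.

\bibitem{Lu2} T.~Lupu. Convergence of the two-dimensional random walk loop-soup clusters to CLE. \emph{J. Eur. Math. Soc.} 21, 2019.

\bibitem{Lu3} T.~Lupu. An equivalence between gauge-twisted and topologically conditioned scalar Gaussian free fields. arXiv:2209.07901, 2022.

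\bibitem{LuW} T.~Lupu and W.~Werner. A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field. \emph{Electron. Commun. Probab.} 21, 2016.

\bibitem{QW} W.~Qian and W.~Werner. Decomposition of Brownian loop-soup clusters. \emph{J. Eur. Math. Soc.} 21, 2019.

\bibitem{SS} O.~Schramm and S.~Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39, 2011.

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.

\bibitem{Ta} S.~J. Taylor. The exact Hausdorff measure of the sample path for planar Brownian motion. \emph{Proc. Cambridge Philos. Soc.} 60, 1964.

\bibitem{Ts} B.~Tsirelson. Brownian local minima, random dense countable sets and random equivalence classes. \emph{Electron. J. Probab.} 11, 2006.

\bibitem{W1} W.~Werner. On the spatial Markov property of soups of unoriented and oriented loops. In \emph{S\'eminaire de Probabilit\'es XLVIII}, Springer, 2016.

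\bibitem{W2} W.~Werner. A switching identity for cable-graph loop soups and Gaussian free fields. arXiv:2502.06754, 2025.

\bibitem{WP} W.~Werner and E.~Powell. \emph{Lecture notes on the Gaussian free field}. Cours Sp\'ecialis\'es 28, Soc. Math. France, 2021.

\bibitem{Wi} H.~S. Witsenhausen. On sequences of pairs of dependent random variables. \emph{SIAM J. Appl. Math.} 28, 1975.

\end{thebibliography}

\end{document}
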